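# Laconic provers and statistical zero knowledge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study interactive proofs in which the prover sends few bits, while the verifier has private coins and may send long messages. We show that every problem with such a proof, with a constant number of prover bits and any constant gap between completeness and soundness, is in $\mathsf{SZK}$. Constant prover communication therefore characterizes statistical zero knowledge. This was known only for one bit, or under restrictions on the error probabilities. The main tool writes a product of two entropies as a linear combination of entropies, using one sample from the underlying distribution.

Both hypotheses are necessary relative to an oracle. Any unbounded number of prover bits leads outside $\mathsf{SZK}$, and so do two bits with any vanishing gap. For two-message proofs with constant gap we locate the corresponding threshold at $(2+o(1))\log\log n$ bits.

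*AMS subject classifications:* Primary 68Q15; secondary 94A17, 94A60.

*Keywords:* interactive proofs, laconic provers, statistical zero knowledge, entropy, oracle separation.

## 1. Introduction

This paper concerns interactive proofs with a *laconic prover*, that is, proofs in which the prover's total communication is very small. They were studied by Goldreich and Håstad [6] and by Goldreich, Vadhan and Wigderson [10]. Two features explain their interest.

- *Power of private coins:* one bit from the prover suffices to prove that two graphs are not isomorphic, although no short classical proof of this is known.
- *Relation to zero knowledge:* every problem with a statistical zero-knowledge proof has a proof in which the prover sends one bit [17].

It is natural to ask for a converse to the second statement. Goldreich, Vadhan and Wigderson proved one for a single prover bit, when the completeness $c$ and soundness $s$ are constants with $c^2>s$. They could also compress a $b$-bit answer into one bit when $s$ is below about $2^{-b/2}$. They left open whether such restrictions are needed. For general constant-round laconic proofs, their upper bound is the larger class $\mathsf{coAM}$.

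Later progress concerned one bit or one answer. Berman, Degwekar, Rothblum and Vasudevan [2] showed that estimating the Jensen–Shannon divergence or the triangular discrimination of two samplable distributions is $\mathsf{SZK}$-complete. We understand that recent work of Hu and Liu [11] removes the condition $c^2>s$ for one bit, even for gaps of order $1/\log n$, and treats a longer answer when $s$ is of order $2^{-b/2}$. We claim no novelty for the one-bit case. To our knowledge, the question remained open for two prover bits with general constant errors.

Here we determine how far the converse extends. Section 2 introduces *entropic functionals*, which are the quantities our reductions can compute. Section 3 shows that all proofs with constant prover communication and constant gap can be turned into zero-knowledge proofs. For two-message proofs, the prover may send almost $2\log\log n$ bits.

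Section 4 gives a criterion for lower bounds against $\mathsf{SZK}$ and applies it to two examples. They show that no relativizing argument can relax either hypothesis of the first result, or improve the leading term of the second. Section 5 compares our methods with earlier ones. Proofs are in three Appendices.

### 1.1. Notation

The input is $x$ and its length is $n$. Complexity classes consist of promise problems. Parameters such as $b(n),c(n),s(n)$ are computable in time polynomial in $n$. We write $[N]=\{1,\dots,N\}$, and $\log$ is in base two.

Entropy is measured in nats, so $H(p)=\sum_z\varphi(p(z))$ with $\varphi(u)=-u\ln u$. A *channel* $C$ is a circuit with an input and its own fair coins, and $C(\mu)$ is the law of its output when the input has law $\mu$. A *sampler* is a channel with no input.

By Fano's inequality, two laws on at most $2^\ell+1$ points, $\ell\ge1$, at total variation distance $\epsilon$ satisfy
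$$|H(p)-H(p')|\le \epsilon\ell+\varphi(\epsilon)+\varphi(1-\epsilon)=O(\ell\sqrt\epsilon).\tag{1.1}$$
Hence the probabilities used inside a channel need only be implemented to a sufficiently small inverse polynomial error. The same holds for the real coefficients below.

## 2. Setting for laconic proofs

The verifier runs in polynomial time and has private coins $r\in\{0,1\}^\rho$. The prover is unbounded, and the lengths of its messages are prescribed by the protocol. The *value* $\operatorname{val}(x)$ is the largest acceptance probability achieved by any prover.

A problem is in $\mathsf{IP}_{c,s}[b]$ if it has a protocol in which the prover sends at most $b(n)$ bits in total, with $\operatorname{val}(x)\ge c(n)$ on yes-instances and $\operatorname{val}(x)\le s(n)$ on no-instances. The *gap* is $c-s$. In a *two-message* proof the verifier asks one question and the prover answers.

Our proofs access $\mathsf{SZK}$ through the completeness of the Entropy Difference problem.

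**Fact 1** ([9, 8]; see also [19]). *A problem is in $\mathsf{SZK}$ if and only if some polynomial-time map takes $x$ to samplers $(C_0,C_1)$ such that $H(C_1)-H(C_0)\ge1$ on yes-instances and $H(C_1)-H(C_0)\le-1$ on no-instances.*

Fact 1 holds relative to every oracle. The samplers then have oracle gates. The map itself makes no queries, since it only assembles circuits from the code of the simulator and the verifier.

### 2.1. Entropic functionals

An *entropy expression* is a function of a law $\mu$ on $\{0,1\}^\rho$ of the form
$$\mu\longmapsto\sum_i\lambda_iH(C_i(\mu)),$$
where the $C_i$ are channels. Its *weight* is $\sum_i|\lambda_i|$.

**Definition 1** (Entropic functional). A family $G=(G_x)$ of real functions of $\mu$ is *entropic* if an algorithm, given $x$ and $m\in\mathbb N$, outputs in time $\operatorname{poly}(n,m)$ an entropy expression of weight $\operatorname{poly}(n,m)$ that is within $1/m$ of $G_x(\mu)$ for **every** law $\mu$.

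Uniformity in $\mu$ is essential. We apply these expressions to the conditional law of the verifier's coins given a partial transcript. The verifier holds one sample from that law, namely its own coins, and in general cannot draw another.

## 3. Zero knowledge from laconic proofs

### 3.1. Main result: constant communication

**Theorem 1** (Main theorem; proven in Appendix A). *Let $b\in\mathbb N$ and $\gamma>0$ be constants, and suppose that $c(n)-s(n)\ge\gamma$. Then*
$$\mathsf{IP}_{c,s}[b]\subseteq\mathsf{SZK}.$$

The $b$ bits may be spread over different rounds, and no further relation between $c$ and $s$ is required.

The value of a protocol is built from conditional expectations and maxima. Conditional expectations of entropic functionals are entropic by the chain rule, and a maximum is close to a polynomial. The main step is therefore to show that entropic functionals can be multiplied, even though only one sample is available.

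**Corollary 1** (Characterization of $\mathsf{SZK}$). *The following are equivalent for a promise problem.*

1. *It has a statistical zero-knowledge proof.*
2. *It has a proof with $O(1)$ prover bits and constant gap.*
3. *It has a two-message proof with one prover bit, completeness $1-2^{-n}$ and soundness $1/2+2^{-n}$.*

Indeed, (1) implies (3) by [17], (3) trivially implies (2), and (2) implies (1) by Theorem 1. Since $\mathsf{SZK}$ is closed under complement [14], so is the class in (2).

### 3.2. Main result for two-message proofs

When the prover speaks only once, its answer may grow with $n$.

**Theorem 2** (Two messages; proven in Appendix B). *Every problem with a two-message proof of constant gap and*
$$b(n)\le2\log\log n-2\log\log\log n+O(1)$$
*prover bits is in $\mathsf{SZK}$.*

The proofs of Theorems 1 and 2 use the verifier only as a subroutine, so both theorems hold relative to every oracle.

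## 4. Lower bounds for two examples

Both examples hide many independent blocks in a table. Let $\mathcal D$ be a law on $\Sigma^B$, where $\Sigma$ is a finite alphabet. Draw independent blocks $e^1,\dots,e^M$ from $\mathcal D$ and a uniformly random bijection $\pi:[MB]\to[M]\times[B]$. The *$\mathcal D$-table* is
$$O(r)=(y,e^y_j),\qquad\text{where }(y,j)=\pi(r).$$
A query reveals which block was hit, but it does not help in hitting that block again.

The *rectangle distance* of two block laws is
$$\operatorname{rect}(\mathcal D_0,\mathcal D_1)=\sup_{f_1,\dots,f_B:\Sigma\to[0,1]}\Big|\,\mathbb E_{\mathcal D_1}\prod_jf_j(e_j)-\mathbb E_{\mathcal D_0}\prod_jf_j(e_j)\Big|.$$

**Theorem 3** (Hidden blocks; proven in Appendix C.1). *Suppose that $\operatorname{rect}(\mathcal D_0,\mathcal D_1)\le\delta$, where $0<\delta\le1$. Let $C$ be a sampler with at most $T$ coins, $T$ output bits and $T$ adaptive queries to the table. Then the expectations of $H(C^O)$ over a $\mathcal D_0$-table and over a $\mathcal D_1$-table differ by*
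$$O\big(T^2(\delta^{1/3}+M^{-1/2})\big).$$
*The implied constant is absolute.*

Here $H(C^O)$ is the entropy of the output for a fixed table. The bound does not depend on $B$ or $\Sigma$.

### 4.1. Two prover bits

In the first example a prover can sometimes predict a bit from a label. The number of distinct labels is random on a logarithmic scale, which hides this property from rectangles.

**Example 1** (Guess or stop). A *part of type* $\beta\in\{0,1\}$ is generated as follows.

1. Choose $J$ uniformly from $\{n,\dots,2n-1\}$ and set $Q=2^J$.
2. Draw $Q$ independent pairs of atoms $(z,0),(z',1)$. Here $z$ is uniform on $\{0,1\}^{5n}$. If $\beta=0$ then $z'=z$, and if $\beta=1$ then $z'$ is an independent copy of $z$.
3. Draw $2^{4n}$ independent entries from the empirical law of these $2Q$ atoms.

A block consists of $L$ parts, which are independent given their types $\beta_1,\dots,\beta_L$. Each entry is tagged with the index $i$ of its part. Under $\mathcal D_1$ the type vector is uniform among vectors with an even number of zeros. Under $\mathcal D_0$ it is uniform among those with an odd number.

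The verifier reads a random table entry $(y,i,z,\text{bit})$ and sends $y$. The prover replies "stop" or "go". After "stop", the verifier accepts with probability $1-1/(2L)$. After "go", it sends $(i,z)$ and accepts if the prover returns the bit.

**Theorem 4** (Proven in Appendix C.3).

1. *Let $\gamma(n)\to0$. Relative to some oracle, there is a language outside $\mathsf{SZK}$ that has a four-message proof with two prover bits and gap at least $\gamma(n)$ for all large $n$.*
2. *Let $b(n)\to\infty$. Relative to some oracle, $\mathsf{IP}_{2/3,1/3}[b]\not\subseteq\mathsf{SZK}$, and four messages suffice.*

The limits may be approached arbitrarily slowly. Thus both constants in Theorem 1 are needed.

### 4.2. Two messages

The second example asks the prover for a common element of two sets, of which the verifier sees only one.

**Example 2** (Intersecting sets). Let $k=2^{b-2}$. Approximating OR on $k$ bits to error $1/3$ requires degree $\Omega(\sqrt k)$ [13]. By linear programming duality there are $d=\Omega(\sqrt k)$ and laws $P_0,P_1$ on $\{0,1\}^k$ that have the same marginals on every set of fewer than $d$ coordinates and satisfy
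$$P_1(u\ne0)-P_0(u\ne0)\ge2/3.$$

To draw a block from $\mathcal D_\beta$, take independently $u\sim P_\beta$, a uniform $v\in\{0,1\}^{k\times2}$ and a uniform $\sigma\in\{1,2\}^k$. Put $w_i=v_{i,\sigma_i}\oplus u_i$. The block has two entries, $v$ and $(\sigma,w)$, each tagged with its kind.

The verifier reads a random table entry and sends its block name $y$. The prover answers with $(i,j,a)\in[k]\times\{1,2\}\times\{0,1\}$, which takes $b$ bits. A verifier holding $v$ accepts if $v_{i,j}=a$. A verifier holding $(\sigma,w)$ accepts if $\sigma_i=j$ and $w_i\ne a$.

**Theorem 5** (Proven in Appendix C.4). *Suppose that $b(n)-2\log\log n\to\infty$. Relative to some oracle, there is a language outside $\mathsf{SZK}$ that has a two-message proof with at most $b(n)$ prover bits, completeness $0.8$ and soundness $0.7$.*

## 5. Discussions and variations

### 5.1. Comparisons with earlier methods

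The reductions in [10, 17] rest on polarization of the statistical distance, which is the origin of the condition $c^2>s$. We reduce directly to Entropy Difference, as [2] does for the Jensen–Shannon divergence. A one-bit proof involves the conditional law of a single bit. Several rounds involve nonlinear functions of nested conditional expectations, and this is what the product construction handles.

That construction sums probabilities against random weights with tail of order $1/w$. The same device estimates entropy in data streams [4]. The additional observation here is that such a sum is the likelihood ratio of a channel.

A laconic prover also has small knowledge complexity. The bounds of [7, 15] for logarithmic knowledge complexity assume negligible error, and they give $\mathsf{BPP}^{\mathsf{NP}}$ and $\mathsf{AM}\cap\mathsf{coAM}$ rather than $\mathsf{SZK}$.

The proof of Theorem 3 is a hybrid argument in which each block is charged in proportion to the probability that it is queried, in the manner of [1]. Example 2 is Sherstov's pattern matrix construction [18], which gives Razborov's bound for disjointness [16]. Other oracle results about $\mathsf{SZK}$ can be found in [3].

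### 5.2. Limitations

Theorems 4 and 5 are oracle separations. An unrelativized version would separate $\mathsf{SZK}$ from $\mathsf{PSPACE}$. The exponent of the running time in Theorem 1 depends on $b$ and $\gamma$, and we have not optimized it. Theorems 2 and 5 leave a window of $O(\log\log\log n)$ bits.

## 6. Conclusion

Interactive proofs with constant prover communication and constant gap decide exactly the problems in $\mathsf{SZK}$. In particular, each can be replaced by a proof with one question and a one-bit answer. Relative to an oracle, the equivalence fails as soon as the communication is unbounded or the gap vanishes. For two-message proofs it persists up to $(2+o(1))\log\log n$ bits.

## Appendix A. Proof of Theorem 1

The theorem follows from three lemmas.

**Lemma 1** (Proven in Section A.1). *Given channels $C,C'$ of size at most $S$ and an integer $m$, one can compute in time $\operatorname{poly}(S,m)$ an entropy expression of weight $\operatorname{poly}(S,m)$ that is within $1/m$ of $H(C(\mu))\,H(C'(\mu))$ for every $\mu$.*

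**Lemma 2** (Proven in Section A.2).

1. *If membership in $A_x\subseteq\{0,1\}^\rho$ is decidable in polynomial time, then $\mu\mapsto\mu(A_x)$ is entropic.*
2. *Any fixed polynomial with rational coefficients in finitely many entropic functionals is entropic.*
3. *Let $G$ be entropic and let $Y=Y_x(r)$ be computable in polynomial time. Write $\mu_y$ for $\mu$ conditioned on $Y=y$. Then $\mu\mapsto\sum_y\mu(Y=y)\,G(\mu_y)$ is entropic.*

**Lemma 3** (Proven in Section A.3). *Consider a proof system with gap at least a constant $\gamma>0$. Suppose one can compute in polynomial time an entropy expression of polynomial weight whose value at the uniform law is within $\gamma/4$ of $\operatorname{val}(x)$. Then the problem is in $\mathsf{SZK}$.*

*Proof of Theorem 1.* By adding dummy bits and empty verifier messages, we may assume that the prover sends exactly $b$ bits, one at a time.

For $a\in\{0,1\}^b$, let $A_a$ be the set of coins on which the verifier accepts when the prover's bits are $a$. For a shorter string $a$, let $Y_a(r)$ list the verifier's messages before the next prover bit, when the earlier prover bits are $a$. Define
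$$V_a(\mu)=\begin{cases}\mu(A_a),&|a|=b,\\[2pt] \sum_y\mu(Y_a=y)\max\{V_{a0}(\mu_y),V_{a1}(\mu_y)\},&|a|<b.\end{cases}$$
By backward induction, $\operatorname{val}(x)$ is $V_a(\mu)$ for $a$ empty and $\mu$ uniform.

We claim that for each $a$ and each constant $\epsilon\in(0,1)$, some entropic functional is uniformly within $\epsilon$ of $V_a$. For $|a|=b$ this is part 1 of Lemma 2.

For $|a|<b$, choose by induction entropic $G_0,G_1$ within $\epsilon/2$ of $V_{a0},V_{a1}$. Choose a rational polynomial $P$ within $\epsilon/2$ of the maximum on $[-1,2]^2$. Then $P(G_0,G_1)$ is entropic by part 2, and it is within $\epsilon$ of $\max\{V_{a0},V_{a1}\}$ at every law. Part 3 completes the induction.

Lemma 2 is used a constant number of times, so all sizes and weights remain polynomial. Take $\epsilon=\gamma/8$, approximate the resulting functional within $\gamma/8$, and apply Lemma 3. ∎

### A.1. Proof of Lemma 1

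Pad the outputs of $C$ and $C'$ to a common length $\ell\ge1$. Let $\theta\le1/2$ be a power of $1/2$, to be chosen at the end. Set
$$N=2^\ell\theta^{-3},\qquad\kappa=1+\ln N,\qquad\eta=\theta\sum_{i=1}^N\frac1i.$$
Thus $\theta\le\eta\le\theta\kappa$.

Identify $[N]$ with the field of $N$ elements, and $\{0,1\}^\ell$ with a subset of it. Let $\mathcal H$ be the set of all affine maps of this field. For uniform $h\in\mathcal H$, the values $h(z)$ are uniform on $[N]$ and pairwise independent. For a law $p$ on $\{0,1\}^\ell$ define the real number
$$\Lambda_p(h)=\theta\sum_zp(z)\frac N{h(z)},$$
where $h(z)$ is read as an integer in $[N]$. Its mean over $h$ is $\eta$, whatever $p$ is.

**Step 1: A channel whose density is linear in $p$.** To *plant* $z$, choose $i\in[N]$ with probability proportional to $1/i$, and then choose $h$ uniformly subject to $h(z)=i$. This is efficient: choose a dyadic interval uniformly, choose $i$ uniformly in it, and correct by rejection sampling. If $z\sim p$, the resulting $h$ has density $\Lambda_p/\eta$ with respect to the uniform law on $\mathcal H$.

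Define a channel $D$ with output $(h,h')\in\mathcal H^2$. On input $r$, it does one of the following, with probabilities proportional to $1,\eta,\eta$.

- It chooses $h$ and $h'$ uniformly.
- It obtains $h$ by planting $C(r)$, and chooses $h'$ uniformly.
- It obtains $h'$ by planting $C'(r)$, and chooses $h$ uniformly.

Write $p=C(\mu)$ and $p'=C'(\mu)$. The density of $D(\mu)$ is $(1+\Lambda_p(h)+\Lambda_{p'}(h'))/(1+2\eta)$. With $f(u)=(1+u)\ln(1+u)$, it follows that
$$H(D(\mu))=\ln\big(|\mathcal H|^2(1+2\eta)\big)-\frac{W(p,p')}{1+2\eta},\qquad W(p,p')=\mathbb E f\big(\Lambda_p(h)+\Lambda_{p'}(h')\big).$$
In this expectation $h$ and $h'$ are independent and uniform.

Let $o$ be a point mass. Replacing $C$, $C'$ or both by a constant channel gives three more channels. Hence
$$\Delta=W(p,p')-W(p,o)-W(o,p')+W(o,o)$$
is an entropy expression in $\mu$ of weight $4(1+2\eta)$.

**Step 2: Factorization.** Since $f(0)=0$, $f'(0)=1$ and $f''(u)=1/(1+u)$, we have
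$$f(u)=u+\int_0^\infty e^{-t}\,\frac{e^{-tu}-1+tu}{t^2}\,dt.$$
Put $F_p(t)=\mathbb Ee^{-t\Lambda_p}$. The constant and linear terms cancel in $\Delta$, and independence of $h$ and $h'$ gives
$$\Delta=\int_0^\infty e^{-t}\,\frac{F_o(t)-F_p(t)}t\cdot\frac{F_o(t)-F_{p'}(t)}t\,dt.\tag{A.1}$$

**Step 3: Each factor is close to an entropy.** Let $\alpha_z=1-\exp(-t\theta p(z)N/h(z))$. Then $1-F_p(t)=\mathbb E[1-\prod_z(1-\alpha_z)]$ and $\sum_z\mathbb E\alpha_z\le t\eta$. The Bonferroni inequalities and pairwise independence yield
$$1-F_p(t)=\sum_z\mathbb E\alpha_z+O(t^2\eta^2).$$

The number $\mathbb E\alpha_z$ is a Riemann sum of a monotone function with values in $[0,1]$. It is therefore within $1/N$ of $I(t\theta p(z))$, where $I(0)=0$ and
$$I(u)=\int_0^1(1-e^{-u/v})\,dv=u\int_u^\infty\frac{1-e^{-w}}{w^2}\,dw.$$
The derivative of $I(u)/u+\ln u$ is $(u-1+e^{-u})/u^2$, which lies in $[0,1/2]$. Hence, for an absolute constant $c_0$ and all $u\ge0$,
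$$I(u)=\varphi(u)+c_0u+O(u^2).$$
Summing over $z$, we obtain
$$1-F_p(t)=t\theta\big(H(p)-\ln(t\theta)+c_0\big)+O(t^2\eta^2+\theta^3).$$
Subtract the same identity for $o$. For $t\ge\theta$ this gives
$$\frac{F_o(t)-F_p(t)}t=\theta H(p)+O\big((1+t)\theta^2\kappa^2\big).\tag{A.2}$$

For every $t>0$, both the left side of (A.2) and $\theta H(p)$ are at most $\theta\kappa$ in absolute value. Using this bound on $(0,\theta)$ and (A.2) on $[\theta,\infty)$, we deduce from (A.1) that
$$\theta^{-2}\Delta=H(p)H(p')+O(\theta\kappa^3).$$
Since $\kappa=O(\ell+\log(1/\theta))$, a choice $\theta=1/\operatorname{poly}(\ell,m)$ makes the error at most $1/(2m)$. By (1.1), the channels can be implemented with a further error of at most $1/(2m)$. ∎

### A.2. Proof of Lemma 2

For part 1, let $Z=1_{A_x}(r)$ and let $U$ be an independent fair bit. Then
$$H(Z,ZU)-H(Z)=\mu(A_x)\ln2.$$

For part 2, constants are multiples of $H(U)$, and closure under linear combinations is immediate. It remains to treat the product of two entropic functionals $G,G'$.

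Taking $m=1$ in Definition 1 shows that $|G|,|G'|\le R$ for some $R=\operatorname{poly}(n)$. Approximate each within $1/(3m(R+1))$, by expressions of weights at most $w,w'\ge1$. The product of these expressions is within $2/(3m)$ of $GG'$. Expand it, and apply Lemma 1 to each product of two entropies with accuracy $1/(3mww')$.

For part 3, the chain rule gives, for every channel $C$,
$$\sum_y\mu(Y=y)\,H(C(\mu_y))=H\big(Y(r),C(r)\big)-H\big(Y(r)\big),\qquad r\sim\mu.\tag{A.3}$$
Apply this to each term of an expression for $G$. The weight at most doubles. The error does not increase, because the expression is accurate at every $\mu_y$. ∎

### A.3. Proof of Lemma 3

Feed uniform inputs to the channels, and subtract the constant $(c+s)/2$, written as a multiple of the entropy of a fair bit. We obtain samplers $C_i$ such that $\sum_i\lambda_iH(C_i)$ is at least $\gamma/4$ on yes-instances and at most $-\gamma/4$ on no-instances.

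Let $S$ be their total output length. Multiply the coefficients by $\lceil4(S+1)/\gamma\rceil$ and round them to integers $k_i$. Rounding changes the sum by at most $S$. So $\sum_ik_iH(C_i)$ is at least $1$ or at most $-1$, respectively.

Concatenate $k_i$ independent copies of each $C_i$ with $k_i>0$ into one sampler, and $|k_i|$ independent copies of each $C_i$ with $k_i<0$ into another. Both have polynomial size, and Fact 1 applies. ∎

## Appendix B. Proof of Theorem 2

We need two lemmas. The first multiplies many probabilities at a cost that is only exponential in their number.

**Lemma 4** (Proven in Section B.1). *Let $A_1,\dots,A_D$ be sets decided by circuits of size at most $S$, and let $j\ge1$. In time $2^{O(D+j)}\operatorname{poly}(S)$ one can compute an entropy expression of weight $2^{O(D+j)}$ that is within $2^{-j}$ of $\prod_i\mu(A_i)$ for every $\mu$.*

**Lemma 5** (Proven in Section B.2). *Fix $\epsilon\in(0,1)$. For all large $K$ there is a polynomial of degree $O(\sqrt K\log K)$ that is within $2\epsilon$ of $\max_ap_a$ on $[0,1]^K$. Its number of monomials, the sum of the absolute values of its coefficients, and the time to compute it are all $2^{O(\sqrt K\log K)}$.*

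*Proof of Theorem 2.* Let $K=2^b$, which we may assume large by adding dummy bits. Let $Y$ be the verifier's question, and let $A_a$ be the set of coins on which answer $a$ is accepted. With $\mu$ uniform,
$$\operatorname{val}(x)=\sum_y\mu(Y=y)\max_a\mu_y(A_a).$$

The hypothesis on $b$ gives $\sqrt K\log K=O(\log n)$. By Lemma 5, the maximum is within $\gamma/8$ of a polynomial of degree $O(\log n)$, with polynomially many monomials and polynomially bounded coefficients. Here $\gamma$ is a constant lower bound on the gap.

Apply Lemma 4 to each monomial, with $j=O(\log n)$ large enough that the total added error is at most $\gamma/8$. Then average over $y$ by (A.3) and apply Lemma 3. ∎

### B.1. Proof of Lemma 4

Adding factors equal to one, assume that $D\ge2$. For $\sigma\in\{\pm1\}^D$ put $w_\sigma(r)=D^{-1}\sum_i\sigma_i1_{A_i}(r)$, and let $u_\sigma\in[-1,1]$ be its mean under $\mu$. Expanding the power shows that
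$$\prod_i\mu(A_i)=\frac{D^D}{D!}\,2^{-D}\sum_\sigma\Big(\prod_i\sigma_i\Big)u_\sigma^D.$$
Since $D^D/D!\le e^D$, it suffices to approximate $u^D$, for $u=u_\sigma$, within $2^{-j}e^{-D}$.

For $t\in[0,1)$, the channel that outputs $1$ with probability $(1+tw_\sigma(r))/3$ and $0$ otherwise has entropy $g(tu)$. Here $g(v)=\sum_kg_kv^k$ is the binary entropy of $(1+v)/3$. Differentiation gives
$$g_k=-\frac{(-1)^k+2^{1-k}}{3k(k-1)}\qquad(k\ge2).$$
In particular $|g_D|\ge1/(6D^2)$, and $|g_k|\le1$ for all $k\ge0$.

Take $m\ge D$. Let $\alpha_i$ be the coefficient of $t^D$ in the $i$th Lagrange basis polynomial for the nodes $0,1/m,\dots,1$. Then $\sum_i\alpha_i(i/m)^k=1_{\{k=D\}}$ for $k\le m$, and
$$\sum_i|\alpha_i|\le\sum_{i=0}^m\frac{2^mm^m}{i!\,(m-i)!}\le(4e)^m\le11^m.$$
Consequently
$$\sum_i\alpha_i\,g\Big(\frac{iu}{32m}\Big)=g_D\Big(\frac u{32}\Big)^D+O\big((11/32)^m\big).$$
Multiply by $32^D/g_D$ and take $m$ to be a sufficiently large constant multiple of $D+j$. ∎

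### B.2. Proof of Lemma 5

Let $T_D$ be the Chebyshev polynomial of degree $D$. Choose $D=O(\sqrt K)$ with $T_D(1+\frac1{2K})\ge1/\epsilon$, and set
$$q(u)=1-\frac{T_D(1+\frac1{2K}-u)}{T_D(1+\frac1{2K})}.$$
On $[0,1]$ we have $0\le q\le1+\epsilon$, and $|q(u)-1|\le\epsilon$ when $u\ge1/(2K)$. Also $q(0)=0$, and Markov's inequality for polynomials gives $|q'|\le4D^2$ on $[0,1]$. Hence $q(u)\le\epsilon$ for $u\le K^{-2}$, once $K$ is large.

Let $J=\lceil1/\epsilon\rceil$. For $j\in[J]$, let $B_j(p)$ be the probability that a binomial variable with parameters $(d,p)$ is at least $d(j-\frac12)/J$. By Hoeffding's inequality, some $d=O(\log K)$ ensures that $B_j(p)\le K^{-2}$ for $p\le(j-1)/J$ and $B_j(p)\ge1/2$ for $p\ge j/J$. Define
$$P(p_1,\dots,p_K)=\frac1J\sum_{j=1}^Jq\Big(\frac1K\sum_aB_j(p_a)\Big).$$

Suppose that $\max_ap_a\in[(j_0-1)/J,\,j_0/J]$. The terms with $j<j_0$ are within $\epsilon$ of one, the terms with $j>j_0$ are within $\epsilon$ of zero, and the remaining term lies in $[0,1+\epsilon]$. The error is therefore at most $\epsilon+1/J\le2\epsilon$.

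The absolute coefficient sums of $q$ and $B_j$ are $2^{O(D)}$ and $2^{O(d)}$, and this norm is submultiplicative. Each monomial of $P$ is a product of at most $D$ univariate monomials, each chosen from $K(d+1)$ possibilities. This gives the stated bounds. ∎

## Appendix C. Proofs of Section 4

### C.1. Proof of Theorem 3

We may assume that $T^2\le M/4$, since otherwise the bound follows from $0\le H(C^O)\le T$.

**Step 1: Clean runs.** Call a run *clean* if it never queries two distinct positions of the same block. Fix the coins and the block contents. After $i<T$ positions have been queried, the image under $\pi$ of a new position is uniform among $MB-i$ possibilities. It lies in a block already visited with probability at most $i/M$, and in any specified block with probability at most $2/M$.

Thus, over the choice of $\pi$, a run fails to be clean with probability at most $T^2/M$. It visits a specified block with probability at most $2T/M$.

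For a fixed table, let $p(\omega)$ be the probability that the run is clean and outputs $\omega$. Send the other runs to a new symbol, apply (1.1), and discard the entropy term of that symbol using $\varphi(u)\le\sqrt u$. By Jensen's inequality, for either block law,
$$\mathbb E\,H(C^O)=\mathbb E\sum_\omega\varphi(p(\omega))+O(T^2M^{-1/2}).\tag{C.1}$$

**Step 2: One block.** Fix $\pi$, a block name $y$, and all blocks other than $y$. Let $q$ be the probability that the run visits block $y$. It does not depend on the content $e$ of that block.

A clean run reads at most one entry of $e$. Therefore
$$p(\omega)=A_\omega+\Lambda_\omega(e),\qquad\Lambda_\omega(e)=\sum_{j=1}^Bw_\omega(j,e_j),\qquad\sum_\omega\Lambda_\omega(e)\le q.$$
Here $A_\omega$ accounts for the clean runs that avoid the block, and $w_\omega(j,e_j)$ for those that read its $j$th entry. All these numbers are nonnegative multiples of $2^{-T}$.

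Write $\nabla=\mathbb E_{e\sim\mathcal D_1}-\mathbb E_{e\sim\mathcal D_0}$.

**Claim 1** (Proven subsequently). $\big|\nabla\sum_\omega\varphi(p(\omega))\big|=O(qT\delta^{1/3})$.

To deduce the theorem, change the law of the blocks from $\mathcal D_0$ to $\mathcal D_1$ one block at a time. In each of the $M$ steps we have $\mathbb Eq\le2T/M$ by Step 1. The total change is $O(T^2\delta^{1/3})$, and (C.1) finishes the proof.

**Step 3: Proof of the claim.** Assume $q>0$. For $t>0$ put
$$U_t(e)=\sum_\omega e^{-tA_\omega}\big(1-e^{-t\Lambda_\omega(e)}\big),\qquad R(t)=\nabla U_t=\nabla\sum_\omega\big(1-e^{-tp(\omega)}\big).$$
Note that $0\le U_t\le tq$.

Let $N_\omega$ be independent Poisson variables with means $\tau e^{-tA_\omega}$. Then
$$e^{-\tau U_t(e)}=\mathbb E_N\prod_{j=1}^B\exp\Big(-t\sum_\omega N_\omega\,w_\omega(j,e_j)\Big).$$
The right side is an average of the products that define the rectangle distance, so $|\nabla e^{-\tau U_t}|\le\delta$. Since $0\le e^{-u}-1+u\le u^2/2$, we get $\tau|R(t)|\le\delta+(\tau tq)^2/2$. The choice $\tau=\sqrt\delta/(tq)$ gives
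$$|R(t)|\le\tfrac32\,tq\sqrt\delta,\qquad\text{and hence}\qquad|R'(0)|\le\tfrac32\,q\sqrt\delta.\tag{C.2}$$

Next we use the identity
$$\varphi(u)=\int_0^\infty\frac{1-e^{-tu}-u(1-e^{-t})}{t^2}\,dt.$$
It holds because both sides vanish at $0$ and $1$ and have second derivative $-1/u$. It implies
$$\nabla\sum_\omega\varphi(p(\omega))=\int_0^\infty\frac{R(t)-R'(0)(1-e^{-t})}{t^2}\,dt.$$
We split this integral into three ranges.

- For $t\le\sqrt\delta$, the function $u\mapsto u^2e^{-tu}$ has derivative in $[0,2]$ on $[0,1]$. Comparing $p(\omega)$ with $A_\omega$ gives $|R''(t)|\le2q$. As $R(0)=0$, the integrand is $O(q)$, and this range contributes $O(q\sqrt\delta)$.
- For $\sqrt\delta<t\le2^T/\sqrt\delta$, the integrand is at most $3q\sqrt\delta/t$ in absolute value, by (C.2). This range contributes $O\big(q\sqrt\delta\,(T+\ln(1/\delta))\big)$.
- For $t>2^T/\sqrt\delta$, observe that for each $e$ at most $2^Tq$ of the numbers $\Lambda_\omega(e)$ are nonzero. Thus $|R(t)|\le2^Tq$, and this range contributes $O(q\sqrt\delta)$.

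Since $\sqrt\delta\ln(1/\delta)=O(\delta^{1/3})$, the claim follows. ∎

### C.2. From block laws to an oracle

**Lemma 6.** *Suppose that for all large $n$ we have block laws with $\operatorname{rect}(\mathcal D_0,\mathcal D_1)\le n^{-\omega(1)}$. Assume that $B$ is a power of two and that $\log B$ and $\log|\Sigma|$ are polynomially bounded. Take $M=2^n$. Suppose that a polynomial-time verifier with access to the table has value at least $c(n)$ on a $\mathcal D_1$-table and at most $s(n)$ on a $\mathcal D_0$-table, each except with probability $2^{-n}$.*

*Then, relative to some oracle, this verifier gives a proof with completeness $c$ and soundness $s$ for a unary language outside $\mathsf{SZK}$.*

*Proof.* For each $n$, the oracle stores a marker bit and a table at addresses of length at least $n$. The verifier rejects $1^n$ if the marker is zero. At marked lengths the table will have value at least $c$ or at most $s$, and $1^n$ is in the language in the first case. Oracle bits that we do not set are zero.

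Enumerate the polynomial-time maps from inputs to pairs of oracle samplers. At the stage devoted to one such map, choose $n$ large, and larger than the sizes of all samplers considered earlier. Mark this length, and let $(C_0,C_1)$ be the image of $1^n$.

Put $X=H(C_1)-H(C_0)$, viewed as a function of the table at length $n$. The samplers have polynomial size. By Theorem 3, the expectations of $X$ under the two block laws differ by $o(1)$.

Suppose that $X\ge1$ for every table of value at least $c$, and $X\le-1$ for every table of value at most $s$. Since $|X|$ is polynomially bounded, the two expectations would differ by at least $2-o(1)$. So for large $n$ some table with value at least $c$ or at most $s$ violates the corresponding inequality. Fix that table.

Later stages do not affect these samplers. Thus every map fails on some input, and the language is outside $\mathsf{SZK}$ by Fact 1. ∎

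### C.3. Proof of Theorem 4

We first bound the rectangle distance for one part of Example 1.

**Claim 2.** *The laws of a part of type $0$ and a part of type $1$ have rectangle distance $O(1/n)$.*

*Proof.* Fix functions $f_j$ with values in $[0,1]$, one for each entry. Let $\nu$ be the empirical law of the atoms, and write $\nu(\cdot)$ for means under it. Set $u_j=\nu(1-f_j)$. The expected value of $\prod_jf_j(e_j)$ is $\mathbb E\prod_j(1-u_j)$.

Given $Q$, the variable $u_j$ is an average of $Q\ge2^n$ independent variables in $[0,1]$. Its mean $m_j$ depends on neither $Q$ nor the type. By Hoeffding's inequality and a union bound, $|u_j-m_j|\le n^{-2}$ for all $j$, except with probability $O(1/n)$.

Put $u_j'=m_j$ if $m_j\ge1/n$, and $u_j'=1-e^{-u_j}$ otherwise. On the event above, $u_j'=(1+O(1/n))u_j$ for every $j$. The function $\prod_j(1-u_j)$ is $1$-Lipschitz in the supremum norm of $(\ln u_j)_j$, because
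$$\sum_ju_j\prod_{k\ne j}(1-u_k)\le1.$$
Coordinates with $u_j=u_j'=0$ can be ignored here. It follows that
$$\mathbb E\prod_j(1-u_j)=a\,\mathbb Ee^{-\nu(g)}+O(1/n),$$
where $a=\prod_{m_j\ge1/n}(1-m_j)\in[0,1]$ and $g=\sum_{m_j<1/n}(1-f_j)\ge0$ do not depend on the type.

Let $\psi_\beta(Q)$ be the expectation of $e^{-\nu(g)}$ for type $\beta$ and $Q$ pairs. With $z$ uniform,
$$\psi_0(Q)=\Big(\mathbb Ee^{-\frac{g(z,0)+g(z,1)}{2Q}}\Big)^Q,\qquad\psi_1(Q)=\Big(\mathbb Ee^{-\frac{g(z,0)}{2Q}}\;\mathbb Ee^{-\frac{g(z,1)}{2Q}}\Big)^Q.$$
The Cauchy–Schwarz inequality gives $\psi_0(Q)\le\psi_1(Q/2)$.

For the other direction let $v=\sum_{i=0,1}\mathbb E(1-e^{-g(z,i)/(2Q)})$. Then $\psi_1(Q)\le e^{-Qv}$ and $\psi_0(Q)\ge(1-v)_+^Q$. These two bounds differ by at most $Qv^2e^{-Qv}\le1/Q$ if $v\le1$, and by at most $e^{-Q}$ otherwise. Hence
$$\psi_1(Q)-1/Q\le\psi_0(Q)\le\psi_1(Q/2).$$

Average over $Q=2^J$. The sum of the $n$ differences $\psi_1(2^{J-1})-\psi_1(2^J)$ telescopes and is at most one. So the averages of $\psi_0$ and $\psi_1$ differ by at most $1/n$. ∎

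*Proof of part 1.* Let $L$ be the largest power of two with $L\le\log n$ and $2^{-L}/(3L)\ge\gamma(n)$. It exists for large $n$ and tends to infinity.

Consider a product $\prod_jf_j(e_j)$ over a whole block. Let $F_i^\beta$ be the expectation of its factors in part $i$ when that part has type $\beta$. The difference of its expectations under $\mathcal D_1$ and $\mathcal D_0$ is exactly
$$2^{1-L}\prod_{i=1}^L(F_i^1-F_i^0).$$
By Claim 2, $\operatorname{rect}(\mathcal D_0,\mathcal D_1)\le(O(1/n))^L=n^{-\omega(1)}$.

We now compute the value. The *guessing rate* of a part is the largest fraction of its entries $(z,\text{bit})$ on which a function of $z$ equals the bit. It lies in $[1/2,1]$.

For type $1$, the guessing rate is one unless some $z$ equals some $z'$. That happens with probability at most $2^{4n}2^{-5n}=2^{-n}$.

For type $0$, the bits are independent and fair given all the labels $z$. If label $z$ occurs $n_z$ times, the conditional expectation of the guessing rate is at most
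$$\frac12+2^{-4n}\sum_z\frac{\sqrt{n_z}}2\le\frac12+\frac12\sqrt{Q\,2^{-4n}}\le\frac12+2^{-n}.$$

Set $s_0=1-1/(2L)$ and $\xi=2^{-L}/L$. The value of the protocol on a block is the maximum of $s_0$ and the average guessing rate of its parts.

Under $\mathcal D_0$ some part has type $0$, so the expected block value is at most $s_0+2^{-n}$. Under $\mathcal D_1$ all parts have type $1$ with probability $2^{1-L}$. So the expected block value is at least
$$s_0+\frac{2^{1-L}(1-L2^{-n})}{2L}\ge s_0+\xi-2^{-n}.$$

The value on the table is the average of $2^n$ independent block values, and $\xi\ge1/(n\log n)$. By Hoeffding's inequality, Lemma 6 applies with $c=s_0+2\xi/3$ and $s=s_0+\xi/3$. The gap is $\xi/3\ge\gamma(n)$. ∎

*Proof of part 2.* We may assume that $b\le n$. Put $t=\lfloor b/2\rfloor$ and apply part 1 with a gap $\gamma\ge2/\sqrt t$ that tends to zero. Run $t$ copies of that protocol in parallel, and accept if at least $t(c+s)/2$ of them accept.

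On a no-instance, any $k$ specified copies all accept with probability at most $s^k$, against every prover [5, Appendix C.1]. For indicator variables with this property, the sum is at least $t(s+\epsilon)$ with probability at most $e^{-2t\epsilon^2}$ [12]. On a yes-instance the prover plays the copies independently, and Hoeffding's inequality applies. Both errors are at most $e^{-t\gamma^2/2}<1/3$. ∎

### C.4. Proof of Theorem 5

We may assume that $b\le\log n$. In Example 2 some answer is accepted at both entries of a block exactly when $u\ne0$, and some answer is always accepted at one entry. So the block value is $1$ if $u\ne0$ and $1/2$ otherwise.

Its mean is at least $5/6$ under $\mathcal D_1$ and at most $2/3$ under $\mathcal D_0$. By Hoeffding's inequality, the condition on values in Lemma 6 holds with $c=0.8$ and $s=0.7$.

It remains to bound the rectangle distance, for which we reproduce the argument of [18]. Let $f(v)$ and $g_\sigma(w)$ take values in $[0,1]$. Put $S_\sigma=\{(i,\sigma_i):i\in S\}$ and $\chi_S(u)=(-1)^{\sum_{i\in S}u_i}$. For fixed $u$, Fourier expansion gives
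$$\mathbb E_{v,\sigma}\,f(v)g_\sigma(w)=\mathbb E_\sigma\sum_{S\subseteq[k]}\widehat f(S_\sigma)\,\widehat{g_\sigma}(S)\,\chi_S(u).$$

The terms with $|S|<d$ have the same mean under $P_0$ and $P_1$. A given subset of $[k]\times\{1,2\}$ can equal $S_\sigma$ for only one $S$, and it does so with probability at most $2^{-|S|}$. By the Cauchy–Schwarz inequality and Parseval's identity, the two expectations differ by at most
$$2\Big(\mathbb E_\sigma\sum_{|S|\ge d}\widehat f(S_\sigma)^2\Big)^{1/2}\le2\cdot2^{-d/2}.$$

Finally, $d=\Omega(2^{b/2})=\omega(\log n)$ by the hypothesis on $b$. The rectangle distance is thus $n^{-\omega(1)}$, and Lemma 6 applies. ∎
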